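# The exact online threshold for random matrix discrepancy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random symmetric $d\times d$ matrices $A_1,\dots,A_N$ arrive one at a time. Each must be signed on arrival, and the goal is to make the operator norm of the signed sum small. We determine the optimum asymptotically whenever $N/d^2\to\tau\in(0,\infty]$. It is the value of a deterministic control problem for repelling particles on a line. The value is the same for Wigner matrices with bounded fourth moments and for Wishart matrices of every rank, and a deterministic polynomial-time algorithm attains it to any fixed accuracy. This gives the exact online threshold at every margin. When all partial sums must stay small over a long horizon, the optimum is $(\pi^{3/2}/\sqrt{48}+o(1))\,d$.

## 1. Introduction

Let $A_1,A_2,\dots$ be independent copies of a real symmetric $d\times d$ matrix $A$ of one of two types.

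* **Wigner.** The entries $A_{ij}$, $i\le j$, are independent and centered, with $\mathbb EA_{ij}^2=(1+\delta_{ij})/d$ and $\mathbb EA_{ij}^4\le K/d^2$ for a fixed $K$. The Gaussian case is the GOE.
* **Wishart.** $A=XX^{\mathsf T}/\sqrt{rd}$, where $X$ is a $d\times r$ standard Gaussian matrix and $1\le r=r(d)\le d$.

We say that $A$ has *all moments* if it is Wishart, or if it is Wigner and every moment of $\sqrt d\,A_{ij}$ is bounded uniformly in $i,j,d$.

An online algorithm chooses $\varepsilon_k\in\{\pm1\}$ as a function of $A_1,\dots,A_k$ and an independent seed. Put $S_k=\sum_{j\le k}\varepsilon_jA_j$. For GOE inputs, random signs give $\|S_N\|_{\rm op}\approx2\sqrt N$. Given a margin $\kappa\in(0,2)$, for which densities $\tau=\lim N/d^2$ can an online algorithm achieve $\|S_N\|_{\rm op}\le\kappa\sqrt N$?

### Previous results

Kunisky and Zhang [14] introduced random matrix discrepancy and gave an online algorithm with $\max_k\|S_k\|_{\rm op}=O(d\log N)$. The terminal bound was improved to $O(d\log d)$ in [13]. The subgaussian online signings of [1, 12], applied to the vectorized matrices, remove the logarithm but do not give a sharp constant.

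The best results on the online threshold are due to Kızıldağ and Li [11], for the GOE. They analyze the *Frobenius-greedy* rule, which minimizes the Frobenius norm of $S_k$ at each step. In our normalization this rule gives $\|S_N\|_{\rm op}/d\to2\sigma(\tau)$, where
$$\dot\sigma=\frac1{2\sigma}-c_*,\qquad\sigma(0)=0,\qquad c_*:=\frac2{\sqrt\pi}.$$
Its threshold is asymptotic to $\pi/(4\kappa^2)$ as $\kappa\downarrow0$. They also show that, for small $\kappa$ and some constant $c>0$, every online algorithm fails when $\tau\le c/\kappa^2$. They propose the problem of characterizing the algorithmic thresholds at fixed $\kappa$.

Offline, Maillard [15] proved satisfiability bounds. As $\kappa\uparrow2$, his necessary density has order $(2-\kappa)^3$, while his sufficient density stays above $5$. Chen and El Alaoui [5] give an offline algorithm with margin $2\sqrt J$, where
$$J=\int\big(\sqrt{\mathbb Eb_t^2}-\sqrt{2\tau}\,\mathbb Eb_t\big)^2dt$$
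for a control $b$ with $\int\mathbb Eb_t^2\,dt=1$. For $\tau<1/2$ we have $J\ge(1-\sqrt{2\tau})^2$, so this guarantee requires $\tau\ge(2-\kappa)^2/8$.

For vectors, exact online thresholds were found by Fiedler, Jackson, Lacker and Niles-Weed [7] and by Jo and Lee [9, 10].

### New results

On $\mathbb R^n$, $n\ge2$, write $\langle x,y\rangle_n=x\cdot y/n$ and $\|x\|_n^2=\langle x,x\rangle_n$. Let $W_n$ be the set of strictly increasing vectors with sum zero. For $q\in W_n$ define the repulsion
$$h_a(q)=\frac1n\sum_{b\ne a}\frac1{q_a-q_b}.$$
A *$c$-path* is a Lipschitz map $q$ from a compact time interval into $W_n$ with $\|\dot q-h(q)\|_n\le c$ almost everywhere. Its initial point is free. Its *terminal radius* is $\|q\|_\infty$ at the final time. Define
$$\rho_n(\tau)=\inf\{\|q(\tau)\|_\infty:\ q\text{ is a }c_*\text{-path on }[0,\tau]\},$$
$$\rho(\tau)=\sup_n\rho_n(\tau),\qquad\rho(\infty)=\sup_\tau\rho(\tau).$$

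**Theorem 1.** There is an absolute constant $C$ with $0\le\rho(\tau)-\rho_n(\tau)\le Cn^{-1/4}$ for all $n$ and all finite $\tau$. Let $A$ be Wigner or Wishart, let $N/d^2\to\tau\in(0,\infty]$, and fix $\delta>0$.

(a) A deterministic online algorithm achieves $\|S_N\|_{\rm op}\le(\rho(\tau)+\delta)d$ with probability $1-o(1)$. It uses one eigendecomposition and $O(d^3)$ arithmetic operations per arrival.

(b) Every online algorithm has $\mathbb P\big(\|S_N\|_{\rm op}\le(\rho(\tau)-\delta)d\big)=o(1)$.

**Theorem 2.** Let $s_*=\pi^{3/2}/\sqrt{48}=0.8037\ldots$, and fix $\delta>0$.

(a) If $A$ has all moments and $N\le d^{O(1)}$, an explicit algorithm of the same kind achieves $\max_{k\le N}\|S_k\|_{\rm op}\le(s_*+\delta)d$ with probability $1-o(1)$.

(b) If $N/d^2\to\infty$, every online algorithm has $\mathbb P\big(\max_{k\le N}\|S_k\|_{\rm op}\le(s_*-\delta)d\big)=o(1)$.

**Theorem 3.** The map $\tau\mapsto\rho(\tau)/\sqrt\tau$ is a continuous decreasing bijection from $(0,\infty)$ onto $(0,2)$. By Theorem 1, its inverse $\tau_{\rm on}(\kappa)$ is the exact online threshold. Moreover:

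(a) $\rho(\tau)<2\sigma(\tau)$ for every $\tau$. Thus Frobenius-greedy is suboptimal at every density.

(b) As $\kappa\downarrow0$, $\kappa^2\tau_{\rm on}(\kappa)\to\rho(\infty)^2$, and
$$0.476\ldots=\frac{\pi}{4\sqrt e}\le\rho(\infty)^2\le\frac{\pi^3}{48}=0.645\ldots$$

(c) As $\kappa\uparrow2$, $\tau_{\rm on}(\kappa)=\Theta\big((2-\kappa)^{5/2}\big)$.

Part (b) improves the constant $\pi/4=0.785\ldots$ of [11]. By (c), for $\kappa$ near $2$ our online algorithm succeeds at lower densities than the offline guarantees of [5, 15], including the nonconstructive one. As in the vector case, the terminal threshold is given by a variational formula, and we do not obtain a closed form for it.

### Method

The starting point is the idea of Jo and Lee [9], who build on [7]: a sign acts as a drift with a fixed Euclidean budget, so the online threshold is the value of a control problem. They pass from a typical coordinate to all coordinates using half-line monotonicity and a final correction block.

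For matrices the eigenbasis moves and the eigenvalues repel, as in Dyson's Brownian motion [6]. We replace half-line monotonicity by majorization, which controls the extreme eigenvalues and makes the control problem convex. We replace the final block by a correction that runs at all times. This correction is Blackwell's approachability rule [4], aimed at the convex hull of a moving conjugacy class. Comparison principles and control problems for the Dyson flow are studied in [2, 3]; we do not use their results.

**Notation.** We write $|\cdot|$ for the Euclidean or Frobenius norm, $\langle M,M'\rangle=\operatorname{tr}(M^{\mathsf T}M')$, and $D_x=\operatorname{diag}(x)$. The cone of nondecreasing vectors in $\mathbb R^n$ is $M_n$. The eigenvalues $\lambda(Y)$ are listed in nondecreasing order. We use Fan's inequality [16]:
$$\max_{O\text{ orthogonal}}\langle OD_gO^{\mathsf T},Y\rangle=g\cdot\lambda(Y)\qquad(g\in M_d).$$
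Constants $C$ may depend on fixed parameters, but never on $d$ or $N$.

## 2. The particle system

For $x,y\in M_n$, write $x\prec y$ if $g\cdot x\le g\cdot y$ for all $g\in M_n$. This is majorization. By Rado's theorem [16], it holds if and only if $x$ is a convex combination of permutations of $y$. In particular it implies $\|x\|_\infty\le\|y\|_\infty$.

Let $\Pi$ be the Euclidean projection onto $M_n$, known as isotonic regression. It satisfies
$$g\cdot(x-\Pi x)\le0\quad(g\in M_n),\qquad\Pi x\cdot(x-\Pi x)=0.\tag{1}$$
The function $\frac12|\Pi x|^2$ is $C^1$ with gradient $\Pi x$. The vector $\Pi x$ is obtained by averaging $x$ over consecutive blocks, in $O(n)$ operations. Hence $\Pi$ preserves the coordinate sum and does not increase $\|\cdot\|_\infty$.

The field $h$ has coordinate sum zero. With respect to $\langle\cdot,\cdot\rangle_n$, it is the gradient of the concave function $U(q)=n^{-2}\sum_{a<b}\log(q_b-q_a)$. Also
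$$\langle g,h(q)\rangle_n=\frac1{n^2}\sum_{a<b}\frac{g_b-g_a}{q_b-q_a},\qquad\|h(q)\|_n^2=\frac1{n^3}\sum_{a\ne b}\frac1{(q_a-q_b)^2}.\tag{2}$$
In the second identity the cross terms cancel over each triple of indices. By the first, for $g\in M_n$ the quantity $\langle g,h(q)\rangle_n$ is convex in $q$ and does not increase when the gaps of $q$ increase.

Let $u^{(n)}_a=(2a-n-1)/n$. By (2),
$$\|h(su^{(n)})\|_n\le\frac{\pi}{\sqrt{12}\,s}=\frac{c_*s_*}{s}.\tag{3}$$
The constant path $s_*u^{(n)}$ therefore shows that $\rho\le s_*$.

**Lemma 4.** Let $\lambda\in M_n$, $z\in W_n$ and $g=\Pi(\lambda-z)$. Then $\lambda-g$ is a convex combination $\sum_\pi w_\pi z_\pi$, where $z_\pi=(z_{\pi(i)})_i$ and each permutation $\pi$ preserves the level sets of $g$.

*Proof.* Put $y=\lambda-g$ and $T_k=\sum_{i>k}(y_i-z_i)$. By (1), $T_k\le0$, $T_0=0$, and
$$0=g\cdot(y-z)=\sum_{k<n}(g_{k+1}-g_k)T_k.$$
So $T_k=0$ at every jump of $g$. On each level set of $g$, the vector $y$ is nondecreasing and is therefore majorized by the restriction of $z$. Apply Rado's theorem on each level set. ∎

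**Lemma 5 (comparison).** Let $z:[0,\tau]\to W_n$ be Lipschitz. Let $b:[0,\tau]\to\mathbb R^n$ be bounded and measurable, with coordinate sum zero. Suppose that, almost everywhere, $\langle g,h(z)-\dot z-b\rangle_n\le0$ for all $g\in M_n$. If $q(0)\in W_n$ and $q(0)\prec z(0)$, then the solution of $\dot q=h(q)-b$ exists in $W_n$ on $[0,\tau]$ and satisfies $q(t)\prec z(t)$.

*Proof.* While the solution exists, put $g=\Pi(q-z)$. Then
$$\frac{d}{dt}\frac12\|g\|_n^2=\langle g,h(q)-b-\dot z\rangle_n\le\langle g,h(q)-h(z)\rangle_n.$$
By Lemma 4, whenever $g_i<g_j$ we have $q_j-q_i\ge\sum_\pi w_\pi(z_{\pi(j)}-z_{\pi(i)})$, and each difference on the right is positive. Convexity of $1/x$, identity (2), and the invariance of $g$ under each $\pi$ give $\langle g,h(q)\rangle_n\le\langle g,h(z)\rangle_n$.

Hence $g\equiv0$, that is, $q\prec z$. In particular $q$ stays bounded. Since
$$\frac d{dt}U(q)=\langle h(q),h(q)-b\rangle_n\ge-\|b\|_n^2/4,$$
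the gaps stay bounded away from zero. The solution therefore exists up to time $\tau$. ∎

Call a Lipschitz map $z$ into $W_n$ a *$c$-barrier* if, almost everywhere,
$$\langle g,h(z)-\dot z\rangle_n\le c\|g\|_n\qquad\text{for all }g\in M_n.$$
By (1), this is equivalent to $\|\Pi(h(z)-\dot z)\|_n\le c$.

Every $c$-path is a $c$-barrier. Conversely, Lemma 5 with $b=\Pi(h(z)-\dot z)$ shows that every $c$-barrier majorizes a $c$-path at all times. So $\rho_n$ may equally be defined using barriers. The barrier condition is jointly convex in $(z,c)$.

If $z$ is a $c$-barrier of duration $T$, then $\omega z(t/\omega^2)$ is a $(c/\omega)$-barrier of duration $\omega^2T$. The same scaling holds for paths. We may also discard an initial time segment. Thus $\rho_n$ is nondecreasing, and a $c$-barrier of duration $T$ and terminal radius $s$ gives
$$\rho_n(\tau)\le s\cdot\max\big(c/c_*,\sqrt{\tau/T}\big).\tag{4}$$

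## 3. Two estimates for one arrival

Wishart matrices have a large trace, which we damp. For symmetric $M$ put
$$\widehat M=M-(1-r^{-1/2})\frac{\operatorname{tr}M}{d}I,$$
with $r=1$ in the Wigner case. Set $\Delta_k=\widehat A_k/d$ and $Y_k=\sum_{j\le k}\varepsilon_j\Delta_j$. Then
$$S_k/d=Y_k+(\sqrt r-1)\frac{\operatorname{tr}Y_k}{d}I.\tag{5}$$
One arrival corresponds to time $d^{-2}$. Below, $p=1$; if $A$ has all moments, $p$ may be any fixed positive integer.

**Lemma 6 (drift budget).** Let $d\ge2$. For deterministic symmetric $M$, put $Z_M=d^{3/2}\langle M,\Delta\rangle$.

(a) $2|M|^2\le\mathbb EZ_M^2\le2|M|^2+(\operatorname{tr}M)^2$.

(b) $\|Z_M\|_{L^{4p}}\le C\|Z_M\|_{L^2}$ and $\mathbb E|Z_M|\ge|M|/C$.

(c) If $\operatorname{tr}M=0$, then $\mathbb E|Z_M|\le c_*|M|+C\|M\|_{\rm op}$.

(d) If $B$ is symmetric with $\operatorname{tr}B=0$ and $|B|\le1$, then $\mathbb E|Z_M|\ge c_*\langle M,B\rangle-C\|B\|_{\rm op}^{1/2}|M|$.

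*Proof.* In both models we can write
$$Z_M=a+\sqrt2\sum_ex_e\xi_e,\qquad x_e=\langle\widehat M,E_e\rangle.$$
Here the $\xi_e$ are independent, with mean zero, variance one and bounded $4p$-th moments. The $E_e$ are orthonormal matrices of nuclear norm at most $\sqrt2$, and their span contains $\widehat M$.

For Wigner matrices, take the standard orthonormal basis of symmetric matrices and $a=0$. For Wishart matrices, take $E_e=v_ev_e^{\mathsf T}$ for an orthonormal eigenbasis $(v_e)$ of $M$, together with $\xi_e=(|X^{\mathsf T}v_e|^2-r)/\sqrt{2r}$ and $a=\operatorname{tr}M$.

Since $|x|^2=|M|^2-(1-1/r)(\operatorname{tr}M)^2/d$, part (a) follows. Rosenthal's inequality and $\mathbb E|Z|\ge(\mathbb EZ^2)^{3/2}(\mathbb EZ^4)^{-1/2}$ give (b).

By the $L^1$ Berry–Esseen theorem [8], the Wasserstein-1 distance between $\sum x_e\xi_e$ and $N(0,|x|^2)$ is at most $|x|^{-2}\sum|x_e|^3\mathbb E|\xi_e|^3\le C\|x\|_\infty$. This proves (c).

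For (d), assume $|M|=1$ and put $b_e=\langle B,E_e\rangle$. Then $|x|,|b|\le1$, $\|b\|_\infty\le\sqrt2\|B\|_{\rm op}$, and $x\cdot b=\langle M,B\rangle$. Let $x'_e=x_e\mathbf 1_{\{|x_e|\le t\}}$, so that $\sum_e|x_e-x_e'|\le1/t$. By Jensen's inequality and Berry–Esseen,
$$\mathbb E|Z_M|\ge\mathbb E\Big|a+\sqrt2\sum x'_e\xi_e\Big|\ge c_*|x'|-Ct\ge c_*\big(x\cdot b-\|b\|_\infty/t\big)-Ct.$$
Take $t=\|B\|_{\rm op}^{1/2}$. ∎

In particular, in every deterministic orthonormal basis,
$$\mathbb E\Delta_{ij}^2=d^{-3}\quad(i\ne j),\qquad\|\Delta_{ij}\|_{L^{4p}}\le Cd^{-3/2}\quad(\text{all }i,j).\tag{6}$$

The next lemma is used for both the upper and the lower bound. It assumes no independence.

**Lemma 7 (rotation).** Let $x,y\in\mathbb R^d$ and $L\ge1$. Let $\Omega$ be a random antisymmetric matrix such that, for all $i,j$,
$$\sum_k\|\Omega_{ik}\|_{L^{4p}}\le Ld^{-1/2},\qquad\|(x_j-x_i)\Omega_{ij}\|_{L^{4p}}\le Ld^{-3/2}.$$
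Put $Q=e^\Omega D_xe^{-\Omega}-D_x-[\Omega,D_x]$. Then $\big\||Q|\big\|_{L^{2p}}\le L^2/d$, and
$$\mathbb E\Big|\langle D_y,Q\rangle+\sum_{i<j}(x_j-x_i)(y_j-y_i)\Omega_{ij}^2\Big|\le L^4d^{-2}|y|.$$

*Proof.* The operator $\mathrm{ad}=[\Omega,\cdot]$ is skew-adjoint, so $e^{s\,\mathrm{ad}}$ is an isometry. We have $(\mathrm{ad}\,D_x)_{ij}=(x_j-x_i)\Omega_{ij}$.

By Hölder's inequality, the entries of $\mathrm{ad}^2D_x$ have $L^{2p}$ norm at most $2L^2d^{-2}$. Likewise, the entries of $\mathrm{ad}^3D_x$ have $L^1$ norm at most $4L^3d^{-5/2}$. Hence $\big\||\mathrm{ad}^2D_x|\big\|_{L^{2p}}\le2L^2/d$. Taylor's formula gives $|Q|\le\frac12|\mathrm{ad}^2D_x|$, which proves the first claim.

Let $H_{ij}=\|\Omega_{ij}\|_{L^4}$ and $D=\operatorname{diag}(|y_i|)$. The row sum bound gives $\|H\|_{\rm op}\le Ld^{-1/2}$. The $L^2$ norms of the entries of
$$\mathrm{ad}^2D_y=\Omega^2D_y-2\Omega D_y\Omega+D_y\Omega^2$$
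are bounded by the entries of $H^2D+2HDH+DH^2$. Thus $\big\||\mathrm{ad}^2D_y|\big\|_{L^2}\le4L^2|y|/d$.

Now let $\varphi(s)=\langle D_y,e^{s\,\mathrm{ad}}D_x\rangle$, so that $\langle D_y,Q\rangle=\varphi(1)-\varphi(0)-\varphi'(0)$. We have
$$\tfrac12\varphi''(0)=-\sum_{i<j}(x_j-x_i)(y_j-y_i)\Omega_{ij}^2,\qquad\mathbb E|\varphi'''(0)|\le\sqrt d\,|y|\cdot4L^3d^{-5/2},$$
$$\mathbb E\sup_s|\varphi''''(s)|\le\mathbb E\big[|\mathrm{ad}^2D_y|\,|\mathrm{ad}^2D_x|\big]\le8L^4d^{-2}|y|.$$
Taylor's formula finishes the proof, since $4/6+8/24=1$. ∎

## 4. The algorithm

Fix target spectra $z^0,\dots,z^N\in W_d$ in advance. At step $k+1$:

1. Diagonalize $Y_k=OD_\lambda O^{\mathsf T}$ with $\lambda\in M_d$.
2. Compute $g=\Pi(\lambda-z^k)$ and $G=OD_gO^{\mathsf T}$.
3. Choose $\varepsilon_{k+1}$ so that $\varepsilon_{k+1}\langle G,\Delta_{k+1}\rangle\le0$, taking $+1$ in a tie.

**Proposition 8.** Fix $0<c<c_*$ and $\eta,\delta>0$. Put $v^k=d^2(z^{k+1}-z^k)$. Suppose that, for all $k<N$ and $i<d$,
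$$z^k_{i+1}-z^k_i\ge\eta/d,\qquad\|v^k\|_\infty\le1/\eta,\qquad\langle g,h(z^k)-v^k\rangle_d\le c\|g\|_d\quad(g\in M_d).$$
Then for every $m\le N$,
$$\mathbb P\big(\|S_m\|_{\rm op}/d>\|z^m\|_\infty+2\delta\big)\le C\nu^{2p-1},\qquad\nu:=d^{-1/2}\log^4d.$$

*Proof.* Let $\mathcal C(z)$ be the convex hull of the matrices with spectrum $z$. Put $\mathsf d_k=\operatorname{dist}(Y_k,\mathcal C(z^k))$, in the Frobenius norm. Averaging over permutations shows that $0\in\mathcal C(z^0)$, so $\mathsf d_0=0$.

Elements of $\mathcal C(z^m)$ are traceless, so $|\operatorname{tr}Y_m|\le\sqrt d\,\mathsf d_m$. By (5) and $r\le d$,
$$\|S_m\|_{\rm op}/d\le\|z^m\|_\infty+2\mathsf d_m.$$
It remains to bound $\mathbb P(\mathsf d_m\ge\delta)$.

*Step 1: the nearest point.* Condition on $Y_k=Y$ and drop the time indices. By Lemma 4,
$$Y-G=\sum_\pi w_\pi Z_\pi,\qquad Z_\pi=O_\pi D_zO_\pi^{\mathsf T},\qquad G=O_\pi D_gO_\pi^{\mathsf T},$$
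where each $O_\pi$ is obtained by permuting the columns of $O$. Thus $Y-G\in\mathcal C(z)$ and $\langle G,Y-G\rangle=g\cdot z$. By Fan's inequality, this is the maximum of $\langle G,\cdot\rangle$ on $\mathcal C(z)$. Hence $Y-G$ is the nearest point to $Y$, and $\mathsf d_k=|G|=|g|$.

*Step 2: absorbing the arrival by rotations.* Fix $\pi$ and work in the basis $O_\pi$. Put $\Omega_{ij}=\varepsilon\Delta_{ij}/(z_j-z_i)$ for $i\ne j$, and $\Omega_{ii}=0$. Then $[\Omega,D_z]$ is the off-diagonal part of $\varepsilon\Delta$. By (6) and the gap assumption, Lemma 7 applies with $x=z$, $y=g$ and $L=C\log d$. Also $\mathbb E|\Omega|^2\le C$.

The matrix $Z_\pi'=e^\Omega D_{z^{k+1}}e^{-\Omega}$ lies in $\mathcal C(z^{k+1})$, and
$$R_\pi:=Z_\pi+\varepsilon\Delta-Z'_\pi=\varepsilon\Delta^{\rm diag}-Q-d^{-2}e^\Omega D_ve^{-\Omega}.$$
Return to the original basis and put $R=\sum w_\pi R_\pi$. Then $Y_{k+1}-\sum w_\pi Z_\pi'=G+R$. Using (6) and Lemma 7, we get
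$$\mathsf d_{k+1}\le|G+R|,\qquad\big\||R|\big\|_{L^{2p}}^2\le Cd^{-2}\log^4d=Cd^{-3/2}\nu.\tag{7}$$

*Step 3: the drift.* Since $G$ is diagonal in each basis $O_\pi$, the sign rule gives $\langle G,\varepsilon\Delta^{\rm diag}\rangle=-|\langle G,\Delta\rangle|$. Also $|e^\Omega D_ve^{-\Omega}-D_v|\le2\|v\|_\infty|\Omega|$. Lemma 7, (6) and (2) now give
$$\mathbb E\langle G,R\rangle\le-\mathbb E|\langle G,\Delta\rangle|+d^{-2}g\cdot(h(z)-v)+Cd^{-2}\log^4d\,|g|.$$

Let $b=\Pi(h(z)-v)$. It has sum zero, and the hypotheses give $|b|\le c\sqrt d$ and $\|b\|_\infty\le C\log d$. Apply (1), and then Lemma 6(d) with $B=OD_bO^{\mathsf T}/(c\sqrt d)$:
$$d^{-2}g\cdot(h(z)-v)\le d^{-2}g\cdot b\le\frac c{c_*}\mathbb E|\langle G,\Delta\rangle|+o(d^{-3/2})|g|.$$
By Lemma 6(b), there is therefore a constant $\gamma>0$ such that, for large $d$,
$$\mathbb E\langle G,R\rangle\le-\alpha\,\mathsf d_k,\qquad\alpha:=\gamma d^{-3/2}.\tag{8}$$

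*Step 4: iteration.* Use the elementary inequality
$$|G+R|^{2p}\le|G|^{2p}+2p|G|^{2p-2}\langle G,R\rangle+C\big(|G|^{2p-2}|R|^2+|R|^{2p}\big).$$
By (7) and $\alpha\le\nu$, the last term has expectation at most $C\alpha(\mathsf d_k^{2p-2}\nu+\nu^{2p-1})$. Young's inequality and (8) give
$$\mathbb E[\mathsf d_{k+1}^{2p}\mid Y_k]\le\mathsf d_k^{2p}-\alpha\,\mathsf d_k^{2p-1}+C\alpha\nu^{2p-1}.$$

Put $\ell_k=\delta+\alpha(m-k)/(2p)$ and $f_k=\min\{1,(\mathsf d_k/\ell_k)^{2p}\}$. If $\mathsf d_k<\ell_k$, Bernoulli's inequality gives
$$\mathsf d_k^{2p}-\alpha\,\mathsf d_k^{2p-1}\le\mathsf d_k^{2p}(1-\alpha/\ell_k)\le\mathsf d_k^{2p}(\ell_{k+1}/\ell_k)^{2p}.$$
If $\mathsf d_k\ge\ell_k$, then $f_{k+1}\le1=f_k$. In both cases
$$\mathbb E[f_{k+1}\mid Y_k]\le f_k+C\alpha\nu^{2p-1}\ell_{k+1}^{-2p}.$$
The sum $\sum_{k<m}\alpha\ell_{k+1}^{-2p}$ is bounded uniformly in $m$ and $d$. Hence $\mathbb P(\mathsf d_m\ge\delta)\le\mathbb Ef_m\le C\nu^{2p-1}$. ∎

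We next convert $n$ particles into $d$ target eigenvalues. Split $\{1,\dots,d\}$ into consecutive blocks $I_1,\dots,I_n$ of sizes $d_a=d/n+O(1)$. The *lift* of $x\in\mathbb R^n$ is the vector equal to $x_a$ on $I_a$. For $g\in\mathbb R^d$, let $\bar g\in\mathbb R^n$ be its vector of block averages.

**Corollary 9.** Fix $n$ and $c,\eta>0$ with $c+4/(\eta\sqrt n)\le c_*$. For each $d$, let $q$ be a $c$-barrier on $[0,N/d^2]$. Suppose these barriers are uniformly Lipschitz and take values in a fixed compact subset of $W_n$. Then, for suitable targets, the algorithm achieves
$$\|S_N\|_{\rm op}/d\le\|q(N/d^2)\|_\infty+2\eta$$
with probability $1-o(1)$.

*Proof.* Let $z^k$ be the lift of $q(k/d^2)$, minus its mean, plus $\eta u^{(d)}$. The mean and its velocity are $O(1/d)$. The gaps of $z^k$ are at least $2\eta/d$, and $\|v^k\|_\infty$ is bounded.

Take $g\in M_d$ with $\|g\|_d=1$, so that $\|\bar g\|_n\le1+o(1)$. In formula (2) for $\langle g,h(z^k)\rangle_d$, pairs in different blocks contribute at most $\langle\bar g,h(q(k/d^2))\rangle_n+o(1)$. Average the barrier inequality over $[k/d^2,(k+1)/d^2]$. It shows that this contribution exceeds $\langle g,v^k\rangle_d$ by at most $c+o(1)$.

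Pairs inside $I_a$ contribute
$$\frac1{2\eta d}\sum_{i\in I_a}(g_i-\bar g_a)H_i,\qquad H_i=\sum_{j\in I_a\setminus\{i\}}\frac1{i-j}.$$
By (2), $\sum_{i\in I_a}H_i^2\le\pi^2d_a/3$. So this contribution is at most
$$(1+o(1))\frac{\pi e_a}{2\sqrt3\,\eta\sqrt n},\qquad e_a^2:=\frac1d\sum_{i\in I_a}(g_i-\bar g_a)^2.$$

We have $e_1,e_n\le1$. For the other blocks, $e_a$ is at most $\sqrt{d_a/d}$ times the oscillation of $g$ on $I_a$. These oscillations sum to at most $\bar g_n-\bar g_1\le2\sqrt n+o(1)$. Thus $\sum_ae_a\le4+o(1)$.

Since $2\pi/\sqrt3<4$, the hypotheses of Proposition 8 hold for large $d$ with a fixed budget below $c_*$. Apply it with $p=1$ and $\delta=\eta/4$. ∎

## 5. Every successful algorithm yields a barrier

**Proposition 10.** Fix $n$, a finite $\tau>0$, and $s'>s>0$. Suppose that, along a sequence $d\to\infty$ with $\liminf N/d^2>\tau$, some online algorithms achieve $\|S_N\|_{\rm op}\le sd$ with probability at least a constant $\beta>0$. Then there is a $c_*$-barrier $z:[0,\tau]\to W_n$ with $\|z(\tau)\|_\infty\le s'$.

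If they achieve $\max_{k\le N}\|S_k\|_{\rm op}\le sd$ with probability at least $\beta$, then one can take $\|z(t)\|_\infty\le s'$ for all $t$.

*Proof.* In this proof, replace $\Delta_k$ and $Y_k$ by their traceless parts. Then (6) still holds, and Lemma 6 gives, for every symmetric $M$,
$$\mathbb E\langle M,\Delta\rangle^2\le2d^{-3}|M|^2,\qquad\mathbb E|\langle M,\Delta\rangle|\le d^{-3/2}\big(c_*|M|+C\|M\|_{\rm op}\big).\tag{9}$$
On the success event $\mathcal E$, the spectrum of $Y_N$ has diameter at most $2s$. In particular $|Y_N|\le2s\sqrt d$.

*Step 1: a final window.* Fix a small $\delta>0$ with $T:=\tau+\delta<\liminf N/d^2$. Put $k_0=N-\lfloor Td^2\rfloor$. By (6) and (9),
$$\mathbb E|Y_{k+1}-Y_{k_0}|^2\le(1+d^{-2})\,\mathbb E|Y_k-Y_{k_0}|^2+C/d.$$
Hence $\mathbb E|Y_k-Y_{k_0}|^2\le Cd$ for $k_0\le k\le N$. This also holds conditionally on the history up to $k_0$.

By Markov's inequality, $\mathcal E\cap\{|Y_{k_0}|\le C'\sqrt d\}$ has probability at least $\beta/2$ for some constant $C'$. Condition on a suitable seed and history, and renumber so that $k_0=0$. We may then assume that $Y_0$ is deterministic, that $\mathbb P(\mathcal E)\ge\beta/2$, and that $\mathbb E|Y_k|^2\le Cd$ throughout the window.

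*Step 2: one arrival.* Fix $g\in M_n$ and numbers $w_{ab}\ge0$ for $a<b$. Define the affine function
$$\Phi(x)=\frac1{n^2}\sum_{a<b}(g_b-g_a)\big(2w_{ab}-w_{ab}^2(x_b-x_a)\big)-c_*\|g\|_n.$$
Let $\tilde g$ be the lift of $g$. For $i<j$, let $\tilde w_{ij}=w_{ab}$ if $i\in I_a$ and $j\in I_b$ with $a<b$, and let $\tilde w_{ij}=0$ otherwise. Put $F(Y)=\tilde g\cdot\lambda(Y)$.

Condition on the past and work in a basis where $Y_k=D_\lambda$ with $\lambda\in M_d$. Define an antisymmetric $\Omega$ by $\Omega_{ij}=\tilde w_{ij}\varepsilon\Delta_{ij}$ for $i<j$. By Fan's inequality,
$$F(Y_{k+1})\ge\big\langle D_{\tilde g}+[\Omega,D_{\tilde g}]+Q,\ D_\lambda+\varepsilon\Delta\big\rangle,$$
where $Q$ is as in Lemma 7 with $x=\tilde g$. That lemma applies with $y=\lambda$ and $L=O(1)$. Expanding gives $F(Y_{k+1})-F(Y_k)\ge J_k-e_k$, where
$$J_k=-|\langle D_{\tilde g},\Delta\rangle|+\sum_{i<j}(\tilde g_j-\tilde g_i)\big(2\tilde w_{ij}-\tilde w_{ij}^2(\lambda_j-\lambda_i)\big)\Delta_{ij}^2$$
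and
$$\mathbb E|e_k|\le Cd^{-2}\,\mathbb E|Y_k|+\mathbb E\big[|Q|\,|\Delta|\big]\le Cd^{-3/2}.$$
By (6) and (9), $\|J_k\|_{L^2}\le C/d$, and
$$\mathbb E[J_k\mid\text{past}]\ge d^{-1}\Big(\Phi(\bar\lambda(Y_k))-o(1)\big(1+\|\bar\lambda(Y_k)\|_n\big)\Big).$$

*Step 3: summation.* Over any range of steps in the window, the errors $e_k$ sum to $O(\sqrt d)$ in $L^1$. The martingale differences $J_k-\mathbb E[J_k\mid\text{past}]$ sum to $O(1)$ in $L^2$. Dividing by $d$ gives, for $k<l$,
$$\langle g,\bar\lambda(Y_l)-\bar\lambda(Y_k)\rangle_n\ge d^{-2}\sum_{j=k}^{l-1}\Phi(\bar\lambda(Y_j))-\mathrm{err}_{k,l},$$
where $\max_{k,l}\mathbb E|\mathrm{err}_{k,l}|=o(1)$. The same holds for $-Y$, which is produced by the opposite signs.

Define
$$x_d(t)=\tfrac12\,\mathbb E\big[\bar\lambda(Y_{\lfloor td^2\rfloor})+\bar\lambda(-Y_{\lfloor td^2\rfloor})\,\big|\,\mathcal E\big],\qquad0\le t\le T.$$
These functions are uniformly bounded, take values in $M_n$, and have coordinate sum $o(1)$. They satisfy $\|x_d(T)\|_\infty\le s$. Since $\Phi$ is affine and $\mathbb P(\mathcal E)\ge\beta/2$,
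$$\langle g,x_d(t')-x_d(t)\rangle_n\ge\int_t^{t'}\Phi(x_d)-o(1),\tag{10}$$
uniformly in $t<t'$. Taking $w=0$, and $g=(0,\dots,0,1)$ or $g=(-1,0,\dots,0)$, gives
$$\|x_d(t)\|_\infty\le s+c_*\sqrt n\,\delta+o(1)\qquad(\tau\le t\le T).$$

*Step 4: the limit.* The averages $y_d(t)=\delta^{-1}\int_t^{t+\delta}x_d$ are uniformly bounded and uniformly Lipschitz on $[0,\tau]$. Since $\Phi$ is affine, (10) gives $\langle g,\dot y_d\rangle_n\ge\Phi(y_d)-o(1)$.

Take a subsequence along which $y_d\to y$ uniformly. This choice does not depend on $(g,w)$. Integrate the last inequality, pass to the limit, and differentiate. At every differentiability point of $y$ we obtain $\langle g,\dot y\rangle_n\ge\Phi(y)$, simultaneously for all $(g,w)$.

Put $z=y+\delta u^{(n)}$, which lies in $W_n$. At such a point choose $w_{ab}=1/(z_b-z_a)$. Then $2w_{ab}-w_{ab}^2(y_b-y_a)\ge w_{ab}$, so
$$\langle g,\dot z\rangle_n\ge\langle g,h(z)\rangle_n-c_*\|g\|_n.$$
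Thus $z$ is a $c_*$-barrier, with $\|z(\tau)\|_\infty\le s+(c_*\sqrt n+1)\delta$. In the second case of the proposition, $\|x_d(t)\|_\infty\le s$ for all $t$, so $\|z(t)\|_\infty\le s+\delta$ for all $t$. Choose $\delta$ small. ∎

## 6. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Suppose that $\|S_N\|_{\rm op}\le sd$ with probability bounded below along a subsequence. Proposition 10 gives $s\ge\rho_n(\tau')$ for all $n$ and all $\tau'<\tau$. For finite $\tau$, (4) gives $\rho_n(\tau)\le\sqrt{\tau/\tau'}\,\rho_n(\tau')$, so $s\ge\rho(\tau)$. For $\tau=\infty$, the same conclusion follows from the definition of $\rho(\infty)$. This proves (b).

For (a), first let $\tau<\infty$. Take $n$ large and put $\eta=n^{-1/4}$, so that $4/(\eta\sqrt n)=4\eta$. Rescale a nearly optimal path for $\rho_n(\tau)$ by $\omega=(1-6\eta/c_*)^{-1}$. Then approximate it by a piecewise linear path with rational nodes.

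This gives a $(c_*-5\eta)$-path $q$, independent of $d$, of duration $T>\tau$ and terminal radius at most $\rho_n(\tau)+C\eta$. The constant $C$ is absolute because $\rho_n\le s_*$. Apply Corollary 9 to the last $N/d^2$ time units of $q$. With probability $1-o(1)$,
$$\|S_N\|_{\rm op}/d\le\rho_n(\tau)+Cn^{-1/4}.$$
This proves (a). Together with (b), it also proves $\rho(\tau)\le\rho_n(\tau)+Cn^{-1/4}$.

If $\tau=\infty$, construct $q$ as above for the finite duration $\tau_0=1/\eta$. Put
$$z(t)=q(t)+(1-t/T)u^{(n)}\quad(0\le t\le T),\qquad z(t)=z(0)\quad(t<0).$$
On $[0,T]$, the gaps of $z$ are at least those of $q$, and the velocity changes by at most $\eta$ in the norm $\|\cdot\|_n$. For $t<0$, the gaps are at least those of $u^{(n)}$, and $\|h(u^{(n)})\|_n\le c_*s_*\le c_*-4\eta$ by (3). So $z$ satisfies the barrier inequality with budget $c_*-4\eta$ on $(-\infty,T]$. Apply Corollary 9 to its last $N/d^2$ time units. ∎

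The explicit lower bounds use the following observation. Let $V(q)=\exp\big(4nU(q)/(n-1)\big)$, the geometric mean of the numbers $(q_b-q_a)^2$ over $a<b$.

**Lemma 11.** Let $\gamma>0$. Along a $c_*$-path, at almost every time when $\|h(q)\|_n\ge(1+\gamma)c_*$,
$$\dot V\ge\frac{4\gamma}{n(1+\gamma)}.$$

*Proof.* At such times $\dot U\ge\|h\|_n(\|h\|_n-c_*)\ge\frac\gamma{1+\gamma}\|h\|_n^2$. By (2) and the arithmetic–geometric mean inequality, $\|h\|_n^2\ge(n-1)/(n^2V)$. ∎

**Proof of Theorem 2.** For (a), use the constant targets $z^k=(s_*+\delta/2)u^{(d)}$. By (3), Proposition 8 applies. Take $p$ large and use a union bound over $m\le N$.

For (b), let $s'<s_*$ and $\|q\|_\infty\le s'$. For each $m$ we have $\sum_a(q_{a+m}-q_a)\le2s'm$. By (2) and Jensen's inequality,
$$\|h(q)\|_n^2\ge\frac2{n^3}\sum_{m=1}^{n-1}\frac{(n-m)^3}{(2s'm)^2}\ \xrightarrow[n\to\infty]{}\ \frac{\pi^2}{12s'^2}>c_*^2.$$
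Fix $n$ large. By Lemma 11, $V$ grows at a fixed positive rate along any $c_*$-path confined to $[-s',s']$. But $0<V\le4s'^2$, so such paths have bounded duration. By Lemma 5, the same holds for barriers. Proposition 10, with $\tau$ large, proves (b). ∎

## 7. Proof of Theorem 3

Let $\mu$ be the semicircle law on $[-2,2]$, and write $\kappa(\tau)=\rho(\tau)/\sqrt\tau$. We use three classical facts [17, 18].

* $\iint\log|x-y|\,d\mu(x)\,d\mu(y)=-1/4$.
* An interval of length $2s$ has transfinite diameter $s/2$. Hence $2U(q)\le\log(s/2)+o(1)$ as $n\to\infty$, uniformly over $\|q\|_\infty\le s$.
* The zeros $x_1<\dots<x_n$ of the Hermite polynomial $\mathrm{He}_n(\sqrt n\,x)$ are symmetric and lie in $(-2,2)$. Their empirical law tends to $\mu$, and the vector $\mathbf x=(x_a)$ satisfies $h(\mathbf x)=\mathbf x/2$.

### 7.1 Bounds on $\rho(\infty)$

We already know that $\rho(\infty)\le s_*$. For the lower bound, fix $R<1/c_*$ and $s<Re^{-1/4}$. Sort and center an independent sample from the semicircle law of radius $R$. By the law of large numbers for U-statistics, this gives vectors $y\in W_n$ with
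$$\|y\|_n\to R/2,\qquad2U(y)\to\log(R/2)-1/4.$$

If $U(q)\le U(y)$, concavity of $U$ and (2) give
$$0\le\langle h(q),y-q\rangle_n\le\|h(q)\|_n\|y\|_n-\frac{n-1}{2n}.$$
Fix $n$ large. Then Lemma 11 applies, with a fixed $\gamma$, whenever $V(q)\le V(y)$. So every sufficiently long $c_*$-path ends with $U(q)\ge U(y)$, which forces $\|q\|_\infty>s$. Therefore $\rho(\infty)\ge e^{-1/4}\sqrt\pi/2$.

### 7.2 Perturbing the semicircle

For $\psi\in C^1([-2,2]^2)$ define
$$\mathcal T\psi(x)=\mathrm{p.v.}\!\int\frac{\psi(x,y)}{x-y}\,d\mu(y)=\frac x2\psi(x,x)+\int\frac{\psi(x,y)-\psi(x,x)}{x-y}\,d\mu(y).$$
The last integrand is continuous, and $h(\mathbf x)=\mathbf x/2$. Hence, as $n\to\infty$,
$$\frac1n\sum_{b\ne a}\frac{\psi(x_a,x_b)}{x_a-x_b}=\mathcal T\psi(x_a)+o(1),\tag{11}$$
uniformly in $a$ and over compact sets of $\psi$ in $C^1$.

Write $f[x,y]=(f(x)-f(y))/(x-y)$ and $\mathcal Nf=\mathcal T(f[\cdot,\cdot])$. The Chebyshev polynomials $p_k$, orthonormal for $\mu$, have generating function
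$$P_\zeta(x)=\frac1{1-\zeta x+\zeta^2}=\sum_{k\ge0}\zeta^kp_k(x).$$
Since $P_\zeta[x,y]=\zeta P_\zeta(x)P_\zeta(y)$ and $\int P_\zeta\,d\mu=1$, we get $\mathcal NP_\zeta=(\zeta x/2-\zeta^2)P_\zeta^2=\frac\zeta2\partial_\zeta P_\zeta$. Thus
$$\mathcal Np_k=\tfrac k2\,p_k.\tag{12}$$

Let $f$ be odd and $C^2$ on $[-2,2]$. Take piecewise smooth Lipschitz functions $s(t)>0$ and $\theta(t)\ge0$ with $\theta\|f'\|_\infty\le1/2$. Consider
$$q_a(t)=s(t)\big(x_a-\theta(t)f(x_a)\big).$$
This lies in $W_n$, and $\|q\|_\infty\le s\,(2-\theta f(2))$. Put $\psi_\theta(x,y)=f[x,y]/(1-\theta f[x,y])$. By (11), $\|\dot q-h(q)\|_n$ converges, uniformly in time, to the $L^2(\mu)$ norm of
$$\Big(\dot s-\frac1{2s}\Big)x-\frac{d(s\theta)}{dt}\,f-\frac\theta s\,\mathcal T\psi_\theta.\tag{13}$$

**Improving on Frobenius-greedy.** On $[t_0,\tau]$, take $s=\sigma$, $f=p_3=x^3-2x$, and $\theta(t)=\theta_0(2t/\tau-1)_+$.

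By (12), $\mathcal T\psi_\theta=\frac32f+O(\theta)$. So (13) equals $-c_*x$, plus a multiple of $f$ with coefficient $O(\theta_0)$, plus $O(\theta_0^2)$. Since $f$ is orthogonal to $x$, its norm is $c_*+O(\theta_0^2)$. Apply (4), and let $n\to\infty$ and then $t_0\to0$. For small $\theta_0$,
$$\rho(\tau)\le\sigma(\tau)(2-4\theta_0)\big(1+O(\theta_0^2)\big)<2\sigma(\tau).$$
This proves part (a).

**Compressing the edge.** Let $0<\delta\le1/4$. On $[t_0,1]$, take $s=\sqrt t$, $\theta=t$, and
$$f(x)=\operatorname{sgn}(x)\frac{(|x|-2+\delta)_+^3}{6\delta^2}.$$
Then $\|f\|_\infty=f(2)=\delta/6$, $\|f'\|_\infty=1/2$ and $\|f''\|_\infty=1/\delta$. Hence $|\psi_\theta|\le2|f[x,y]|\le1$, and $\psi_\theta$ is $O(1/\delta)$-Lipschitz.

If $|x|\le2-2\delta$, then
$$|\mathcal T\psi_\theta(x)|\le\int\frac{2|f(y)|}{(x-y)^2}\,d\mu(y)\le\frac{C\delta^{5/2}}{(2-|x|)^2}.$$

If $|x|>2-2\delta$, split the integral at $|y-x|=\delta$. The near part is $O(\sqrt\delta)$, because the density of $\mu$ is $\frac12$-Hölder and is $O(\sqrt\delta)$ there. In the far part, $|\psi_\theta|\le\delta/|x-y|$ and the density is $O(|x-y|^{1/2})$. So this part is also $O(\sqrt\delta)$.

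Integrating these bounds gives $\|\mathcal T\psi_\theta\|_{L^2(\mu)}^2\le C\delta^{5/2}$. Also $\|f\|^2_{L^2(\mu)}\le C\delta^{7/2}$. The first term of (13) vanishes, so (13) has norm at most $C\delta^{5/4}$. By (4), with an absolute constant $C$,
$$\kappa(\tau)\le2-\delta/6\qquad\text{whenever }\tau\ge C\delta^{5/2}.\tag{14}$$

### 7.3 The matching bound at the edge

Suppose $\kappa(\tau)<2-\delta$ with $0<\delta\le1/4$, and put $c=c_*\sqrt\tau$. By scaling, for each $n$ there is a $c$-barrier $z$ of duration one and terminal radius at most $2-\delta$.

Choose $t_0\in(0,1/n)$ so small that the initial point of $z$ majorizes $\sqrt{t_0}\,\mathbf x$. Parametrize $z$ by $[t_0,1+t_0]$. Put $b=\Pi(h(z)-\dot z)$ and solve
$$\dot q=h(q)-b,\qquad q(t_0)=\sqrt{t_0}\,\mathbf x.$$

Lemma 5 gives $q\prec z$. It also gives $q\prec\sqrt t\,\mathbf x$. Indeed, $\sqrt t\,\mathbf x$ solves $\dot y=h(y)$, and $\langle g,b\rangle_n\ge0$ for $g\in M_n$ by Chebyshev's sum inequality. Put $e=q-\sqrt t\,\mathbf x$. Since $h$ is the gradient of a concave function, $\|e(t)\|_n\le ct$.

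Let $\zeta=(1-\sqrt\delta)\sqrt t$, and use the nondecreasing test function
$$g_t(x)=\frac{1-\zeta^2}{(1-\zeta x+\zeta^2)^2}=\sum_k(k+1)\zeta^kp_k(x).$$
By (12), $\partial_tg_t=\mathcal Ng_t/t$. Also $\|g_t\|_{L^2(\mu)}^2\le2(1-\zeta^2)^{-3}$.

Identify $g_t$ with its vector of values at the $x_a$. The tangent-line bound for $1/x$ in (2), followed by (11), gives
$$\langle g_t,h(q)-h(\sqrt t\,\mathbf x)\rangle_n\ge-t^{-1}\langle\mathcal Ng_t,e\rangle_n-o(1).$$
The error is uniform in $t$, because $\|e\|_n/t\le c$. Hence $\frac d{dt}\langle g_t,e\rangle_n\ge-c\|g_t\|_{L^2(\mu)}-o(1)$. Integrating, we find that at the final time
$$\langle g,e\rangle_n\ge-Cc\,\delta^{-1/4}-o(1).$$

On the other hand, $q\prec\sqrt t\,\mathbf x$ gives $\langle\min\{g,g(2-\delta)\},e\rangle_n\le0$. At the final time, $e_a\le2-\delta-x_a$ whenever $x_a>0$. Therefore
$$\langle g,e\rangle_n\le-\int_{2-\delta}^2\big(g_1(x)-g_1(2-\delta)\big)(x-2+\delta)\,d\mu(x)+o(1).$$
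At $t=1$ we have $1-\zeta x+\zeta^2=\delta+\zeta(2-x)$. On $[2-\delta/2,2]$, the first factor in the integral is therefore at least $\delta^{-3/2}/C$, and the second is at least $\delta/2$. This interval has mass at least $\delta^{3/2}/C$. So the integral is at least $\delta/C$.

Letting $n\to\infty$ gives $c\ge\delta^{5/4}/C$. That is, with an absolute constant $C$,
$$\kappa(\tau)<2-\delta\quad\Longrightarrow\quad\tau\ge\delta^{5/2}/C.\tag{15}$$

### 7.4 Conclusion

By scaling, $\rho_n(\tau)/\sqrt\tau$ is the infimum of the terminal radii of $(c_*\sqrt\tau)$-barriers of duration one. The barrier condition is jointly convex, so this is a convex function of $\sqrt\tau$. Its limit $\kappa(\tau)$ is also convex in $\sqrt\tau$.

By (14) and (15), $\kappa(\tau)<2$ for all $\tau$, and $\kappa(\tau)\to2$ as $\tau\downarrow0$. Since $\rho$ is nondecreasing and bounded, $\kappa(\tau)$ is positive and tends to zero as $\tau\to\infty$. A positive convex function on $(0,\infty)$ that tends to zero is continuous and strictly decreasing. This proves the bijection statement.

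Part (a) was proved in Section 7.2. Part (b) follows from Section 7.1 and the identity $\kappa^2\tau_{\rm on}(\kappa)=\rho(\tau_{\rm on}(\kappa))^2$. Part (c) follows from (14) and (15). ∎
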